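\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Pure States with Prescribed Occupation Numbers]
{The Existence of Pure States with Prescribed Occupation Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which, given occupation numbers for $N$ fermions in $d$ orbitals, either constructs a pure state that has them up to an error $\eps$ or correctly reports that no pure state has them. It runs in time polynomial in $d$ and $1/\eps$, uniformly in $N$. We also show that the exact problem is in $\mathrm{NP}\cap\mathrm{coNP}$. Both results hold for the one-body marginals of arbitrarily many distinguishable particles. Earlier bounds were polynomial in the dimension of the Hilbert space, which is exponential here. The proofs use the root matrix notation from Payne's work on nilpotent Lie groups.
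\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The \emph{occupation numbers} of a unit vector in $\bigwedge^N\C^d$, that is, of a pure state of $N$ fermions in $d$ orbitals, are the eigenvalues of its one-body density matrix. The \emph{one-body pure $N$-representability problem} is to decide whether $d$ given numbers are the occupation numbers of some pure state.

There are three reasons to ask for an efficient solution. First, the answer is the exact form of the Pauli principle. For mixed states, Coleman \cite{Col} showed that the numbers need only lie in $[0,1]$ and sum to $N$. Borland and Dennis \cite{BD} found that pure states obey further constraints, and these have consequences for the structure of ground states \cite{SGC}. Klyachko \cite{Kly} and Altunbulak and Klyachko \cite{AK}, building on Berenstein and Sjamaar \cite{BS}, described all the constraints by Schubert calculus. Explicit lists have been computed only for small $N$ and $d$; see \cite{BDR,vdB} for current methods of computing such polytopes.

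Second, the problem lies between an easy problem and a hard one. The one-body problem for mixed states is settled by Coleman's theorem, while the two-body problem is QMA-complete at inverse polynomial accuracy \cite{LCV}. For distinguishable particles, the one-body pure problem has a simple solution when every particle is a qubit \cite{HSS}, but no comparable solution is known in general.

Third, it is a basic instance of membership in a moment polytope. B\"urgisser, Christandl, Mulmuley and Walter \cite{BCMW} placed such problems in $\mathrm{NP}\cap\mathrm{coNP}$ when the dimension of the representation is counted in the size of the input. B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson \cite{BF1,BF2} gave randomized algorithms for approximate membership, which begin by drawing a random vector of the representation. (See \cite{DSW} for recent work on optimization over these polytopes.) These results give polynomial bounds when the number of particles is fixed. In general the dimension $\binom dN$ is exponential in $d$. As far as we know, it has been open whether the approximate problem can then be solved in polynomial time, and whether the exact problem is in $\mathrm{NP}$ or in $\mathrm{coNP}$.

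We answer these questions affirmatively, using notation from the geometry of nilpotent Lie groups. Payne \cite{Pay} records the nonzero structure constants of a metric algebra in a root matrix $Y$ and their squares in a vector $[\alpha^2]$. In a basis of Ricci eigenvectors, the Ricci eigenvalues are the entries of $-\frac12Y^T[\alpha^2]$, and the soliton equation becomes a linear system for $[\alpha^2]$ with matrix $U=YY^T$. A solution grades the algebra, and structures whose index sets do not overlap can be added.

All of this has an analogue for states. Indeed, a real three-form is the array of structure constants of a skew algebra, and Payne's nil-Ricci endomorphism of that algebra is $-\frac12$ times the density matrix of the form. Our algorithm evaluates the residual of the analogous soliton equation at the current state. If the residual is large, rescaling the orbitals improves the state. If it is small, the state is nearly graded, and we show that it can be improved by adding at most $d^2$ basis vectors of low degree. The full Hilbert space is never written down.

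The soliton equation for a general representation, as the equation for critical points of the norm of the moment map, is due to Kirwan \cite{Kir} and Ness \cite{Nes}. Kirwan's theory implies that this norm has no local minima other than the global ones. Our main estimate is a quantitative and sparse form of that fact. Non-overlapping supports were also used by Dadok and Kac \cite{DK}, and for fermions in \cite{AK}.

\subsection{Summary of Results}
Fix $1\le N\le d$. A \emph{configuration} is an $N$-element subset $I$ of $\{1,\dots,d\}$. The corresponding wedge products $e_I$ form an orthonormal basis of $\bigwedge^N\C^d$. A $d\times d$ matrix $X$ acts on this space as a derivation, denoted $\hat X$. The \emph{density matrix} of a vector $\psi$ is the Hermitian matrix $\rho(\psi)$ defined by
\[ \tr(\rho(\psi)X)=\la\psi,\hat X\psi\ra\qquad\text{for all }X. \]
Inner products are conjugate linear in the first variable, and matrices carry the Frobenius norm.

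A \emph{system} is a set $\Lambda$ of configurations, together with a partition of $\{1,\dots,d\}$ into \emph{species}, with the following property: if $I\in\Lambda$, $j\in I$ and $i\notin I$, then $(I\setminus\{j\})\cup\{i\}$ is in $\Lambda$ exactly when $i$ and $j$ are in the same species. A system is a disjoint union of \emph{sectors}, each consisting of all configurations that have prescribed numbers of elements in the species. A system with one sector is \emph{simple}, and is specified by the partition and these numbers. For any set $\Gamma$ of configurations let $V_\Gamma=\Span\{e_I\mid I\in\Gamma\}$.

A simple system with one species has $V_\Lambda=\bigwedge^N\C^d$. A simple system with one particle in each species has $V_\Lambda=\C^{d_1}\otimes\dots\otimes\C^{d_N}$, where $d=d_1+\dots+d_N$, and then $\rho(\psi)$ is the direct sum of the $N$ marginals of $\psi$. We call $p\in\R^d$ \emph{representable} if $\diag(p)=\rho(\psi)$ for a unit vector $\psi\in V_\Lambda$. A \emph{Slater determinant} is a vector of the form $u_1\wedge\dots\wedge u_N$.

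\begin{theorem}\label{algorithm}
There is a deterministic algorithm whose input is a simple system, a rational vector $p\in\R^d$ and a rational $\eps\in(0,1]$, and which does one of the following.
\begin{enumerate}
\item It outputs a list of Slater determinants, with entries in $\mathbb Q(\sqrt{-1})$, whose sum $\psi\in V_\Lambda$ is nonzero and satisfies
\[ \bigl\|\rho(\psi)/\|\psi\|^2-\diag(p)\bigr\|\le\eps. \]
\item It reports, correctly, that $p$ is not representable.
\end{enumerate}
Its running time is bounded by a fixed polynomial in $d$, $1/\eps$ and the bit length of the input.
\end{theorem}

\begin{theorem}\label{exact}
The problem of deciding whether a rational vector is representable for a given simple system is in $\mathrm{NP}\cap\mathrm{coNP}$.
\end{theorem}

Thus the one-body problem is in $\mathrm P$ at the accuracy at which the two-body problem is QMA-complete. The exact one-body problem is not $\mathrm{NP}$-hard unless $\mathrm{NP}=\mathrm{coNP}$. We do not prove that the exact problem is in $\mathrm P$, and the exponents in our running time are large.

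We now introduce the combinatorial objects used in the proofs. The \emph{root vector} $Y_I$ of a configuration is its indicator vector, written as a row. The \emph{root matrix} $Y_\Gamma$ has the rows $Y_I$, $I\in\Gamma$, and we put
\[ \cone(\Gamma)=\{Y_\Gamma^Tv\mid v\ge0\}. \]
A vector in $\R^d$ is \emph{sorted} if its entries are nonincreasing on each species. A \emph{target} is a sorted vector whose entries sum to $N$.

Let $E_{ij}$ denote the matrix units. A subset $D$ of a system $\Lambda$ is \emph{admissible} if there is a $\phi\in V_{\Lambda\setminus D}$ for which the matrix
\begin{equation}\label{tangent}
 \bigl(\la e_I,\hat E_{ij}\phi\ra\bigr)
\end{equation}
has rank $|D|$. Here the rows are indexed by $I\in D$ and the columns by pairs $i>j$ in the same species. The empty set is admissible, and every admissible set has fewer than $d^2$ elements.

\begin{theorem}\label{criterion}
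A target $p$ is representable for a system $\Lambda$ if and only if $p\in\cone(\Lambda\setminus D)$ for every admissible set $D$.
\end{theorem}

In substance this criterion is known. It combines Franz's description of moment polytopes by supports \cite{Fra} with the tangent condition of Ressayre \cite{Res} and of Vergne and Walter \cite{VW}. What we need is an effective proof of it. Sections \ref{roots} and \ref{admissible} prepare this proof, Section \ref{conditions} gives it, and Section \ref{running} turns it into the algorithm.

In Section \ref{adding} we find short descriptions of representable vectors. A vector $h\in\R^d$ \emph{cuts} from $\Lambda$ the system $\{I\in\Lambda\mid Y_Ih=0\}$, whose species are obtained by subdividing the old species according to the values of $h$. A sector $\Sigma$ is \emph{large} if $|\Sigma|\ge d^3$. Its \emph{centroid} $\omega_\Sigma$ is the average of the vectors $Y_I^T$, $I\in\Sigma$. It is constant on each species.

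\begin{theorem}\label{structure}
A target $p$ is representable for a system $\Lambda_0$ if and only if
\begin{equation}\label{decomposition}
 \diag(p)=\sum_{j=0}^{m-1}t_j\diag(\omega_{\Sigma_j})+\rho(\psi)
\end{equation}
for some $m\le d$ and data of the following kind: each $\Lambda_{j+1}$ is cut from $\Lambda_j$ by an integer vector with entries of absolute value at most $d!$, each $\Sigma_j$ is a large sector of $\Lambda_j$, each $t_j$ is nonnegative, and $\psi\in V_{\Lambda_m}$ has at most $d^5$ nonzero coefficients.
\end{theorem}

In Section \ref{certificates} we deduce Theorem \ref{exact} from Theorems \ref{criterion} and \ref{structure}.

\section{Preliminaries}

\subsection{Density matrices}
Define $\rho(\phi,\psi)$ by $\tr(\rho(\phi,\psi)X)=\la\phi,\hat X\psi\ra$. Its $(j,i)$ entry is $\la\phi,\hat E_{ij}\psi\ra$, and $\rho(\psi,\phi)=\rho(\phi,\psi)^*$. If $X=uv^*$ with $u$ and $v$ unit vectors, then $\hat X$ is contraction with $v$ followed by exterior multiplication by $u$, and has operator norm at most one. By the singular value decomposition, the operator norm of $\hat X$ is always at most $\sqrt d\,\|X\|$. Hence
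\begin{equation}\label{bilinear}
 \|\rho(\phi,\psi)\|\le\sqrt d\,\|\phi\|\,\|\psi\|.
\end{equation}

Given a system, let $G$ be the group of invertible matrices that are block diagonal with respect to the species, and let $K$ be its unitary subgroup. The group $G$ acts on $V_\Lambda$ by $g(u_1\wedge\dots\wedge u_N)=gu_1\wedge\dots\wedge gu_N$, and $\rho(k\psi)=k\rho(\psi)k^{-1}$ for $k\in K$. If $A$ is a block diagonal Hermitian matrix with sorted eigenvalue vector $a$, and $p$ is sorted, then the Hoffman--Wielandt inequality \cite{HW}, applied to each block, gives
\begin{equation}\label{HW}
 \min_{k\in K}\|A-k\diag(p)k^{-1}\|=\|a-p\|.
\end{equation}

\subsection{Cones and configurations}
We use two standard facts about a cone in $\R^n$ generated by finitely many vectors \cite{Sch}. Each of its points is a nonnegative combination of at most $n$ generators (Carath\'eodory's theorem). If the generators have entries in $\{0,1\}$, then by Cramer's rule the cone is defined by finitely many inequalities $x\cdot h\ge0$, where $h$ is an integer vector with $|h_i|\le n!$.

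\begin{lemma}\label{listing}
Let $\Lambda$ be simple, let $h\in\R^d$ and $c\in\R$ be rational, and let $D=\{I\in\Lambda\mid Y_Ih<c\}$. One can list $\min(|D|,d^2)$ elements of $D$ in polynomial time.
\end{lemma}

\begin{proof}
Let $I_0\in\Lambda$ consist, in each species, of indices with the smallest values of $h$. If $I\neq I_0$, then some species contains $j\in I\setminus I_0$ and $i\in I_0\setminus I$, and exchanging $j$ for $i$ does not increase $Y_Ih$. So if $D$ is nonempty, it contains $I_0$ and is connected by single exchanges. Each configuration admits at most $d^2$ exchanges. Search $D$ from $I_0$, and stop if $d^2$ elements have been found.
\end{proof}

\section{Density matrices and the root matrix}\label{roots}

\subsection{Occupation numbers}
Let $\psi=\sum\alpha_Ie_I$. Let $Y$ be the root matrix of the set of $I$ with $\alpha_I\ne0$, let $U=YY^T$ be its \emph{Gram matrix}, and let $[\alpha^2]$ be the column of the corresponding numbers $|\alpha_I|^2$. The next theorem is the counterpart of the formula for the Ricci vector in \cite{Pay}.

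\begin{theorem}\label{formula}
Let $\Lambda$ be a system and let $\psi\in V_\Lambda$. Then $\rho(\psi)$ is block diagonal, and its diagonal is $Y^T[\alpha^2]$. If $\psi_\Sigma$ denotes the component of $\psi$ in the sector $\Sigma$, then for all numbers $v_\Sigma\ge0$,
\[ \rho\Bigl(\sum_\Sigma\sqrt{v_\Sigma}\,\psi_\Sigma\Bigr)=\sum_\Sigma v_\Sigma\,\rho(\psi_\Sigma). \]
\end{theorem}

\begin{proof}
The operator $\hat E_{ii}$ is the projection onto the span of the $e_I$ with $i\in I$, which gives the diagonal. For $i\ne j$, the number $\la e_J,\hat E_{ij}e_I\ra$ vanishes unless $J$ is obtained from $I$ by exchanging $j$ for $i$. If $I$ and $J$ are both in $\Lambda$, this forces $i$ and $j$ into the same species, and $I$ and $J$ into the same sector.
\end{proof}

\subsection{The soliton condition}
Let $p$ be a target and let $\psi$ be a unit vector. We put
\begin{equation}\label{notation}
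 h=Y^T[\alpha^2]-p,\qquad \kappa=\|h\|^2,\qquad \beta=(p+h)\cdot h=p\cdot h+\kappa,
\end{equation}
and $P=\diag(p)$, $H=\diag(h)$. By Theorem \ref{formula}, $\beta=\la\psi,\hat H\psi\ra$. The \emph{residual} of $\psi$ is $\sigma=\|\hat H\psi-\beta\psi\|$, and $\psi$ is a \emph{soliton} for $p$ if $\sigma=0$. As in Theorem 1 of \cite{Pay}, this is a linear condition on $[\alpha^2]$ and $\beta$. We write $\mathbf 1$ for a column of ones.

\begin{theorem}\label{soliton}
The residual satisfies
\begin{equation}\label{residual}
 \sigma^2=\sum_I|\alpha_I|^2(Y_Ih-\beta)^2,
\end{equation}
and $\psi$ is a soliton for $p$ if and only if $U[\alpha^2]=Yp+\beta\mathbf 1$.
\end{theorem}

\begin{proof}
We have $\hat He_I=(Y_Ih)e_I$ and $Yh=U[\alpha^2]-Yp$.
\end{proof}

We call $Y_Ih$ the \emph{degree} of $I$. Equation \eqref{residual} says that a state with small residual is concentrated in degrees near $\beta$.

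\begin{example}\label{BDexample}
Let $N=3$ and $d=6$, with one species, and let $p=(1,1,\frac12,\frac12,0,0)^T$. Consider states supported on the configurations $123$, $145$ and $246$. No two of these differ by one exchange, so the density matrix is diagonal. The soliton condition is
\[ \begin{bmatrix}3&1&1\\1&3&1\\1&1&3\end{bmatrix}[\alpha^2]
 =\frac12\begin{bmatrix}5\\3\\3\end{bmatrix}+\beta\mathbf 1 . \]
The solution with entries summing to one is $[\alpha^2]=\frac16(4,1,1)^T$, with $\beta=-\frac16$. The occupation numbers are $\frac16(5,5,4,2,1,1)$, so that $h=\frac16(-1,-1,1,-1,1,1)^T$ and $\kappa=\frac16$. We return to this soliton in Example \ref{BDagain}.
\end{example}

\section{Properties of admissible sets}\label{admissible}

Admissible sets give inequalities for occupation numbers. The argument is the usual one for eigenvalue inequalities (compare \cite{Kly}), and we include it because we need the case of equality.

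\begin{theorem}\label{necessity}
Let $D$ be admissible, and let $h\in\R^d$ be any vector with $Y_Ih\ge0$ for all $I\in\Lambda\setminus D$. Suppose that $\psi\in V_\Lambda$ and $\rho(\psi)=\diag(a)$ with $a$ sorted. Then $a\cdot h\ge0$. If $a\cdot h=0$, then some element of $K$ moves $\psi$ into $V_{\Lambda'}$, where $\Lambda'$ is cut from $\Lambda$ by $h$.
\end{theorem}

\begin{proof}
Let $G_-$ be the group of lower unitriangular matrices in $G$. Admissibility says that the map $G_-\times V_{\Lambda\setminus D}\to V_\Lambda$ given by the action has a surjective differential at some point $(\Id,\phi)$. Its image therefore contains a nonempty Zariski open set, and is dense in the usual topology. Write $\psi=\lim u_n\phi_n$ with $u_n\in G_-$ and $\phi_n\in V_{\Lambda\setminus D}$.

Put $F_s=\Span\{e_i\mid a_i\le s\}$ and $F^t=\Span\{e_i\mid h_i\ge t\}$. By the Gram--Schmidt process in each species, $u_n=k_nb_n$, where $k_n\in K$ and $b_n\in G$ preserves every $F^t$. Such a matrix $b_n$ preserves
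\[ W=\Span\{e_I\mid I\in\Lambda,\ Y_Ih\ge0\}. \]
Passing to a subsequence, we have $k_n\to k$ and $k^{-1}\psi\in W$.

Since $a$ is sorted, $u_n$ preserves every $F_s$. Write $\Pi(F)$ for the orthogonal projection onto $F$. As $k_nF^t=u_nF^t$,
\begin{align*}
 \tr\bigl(\Pi(F_s)\Pi(k_nF^t)\bigr)&\ge\dim(F_s\cap u_nF^t)\\
 &=\dim(F_s\cap F^t)=\tr\bigl(\Pi(F_s)\Pi(F^t)\bigr).
\end{align*}
Up to multiples of the identity, $\diag(a)$ is a nonpositive combination of the $\Pi(F_s)$, and $H=\diag(h)$ is a nonnegative combination of the $\Pi(F^t)$. Hence $\tr(\diag(a)k_nHk_n^{-1})\le a\cdot h$. In the limit,
\[ 0\le\la k^{-1}\psi,\hat Hk^{-1}\psi\ra=\tr(\diag(a)kHk^{-1})\le a\cdot h. \]
If $a\cdot h=0$, then $k^{-1}\psi$ lies in the kernel of $\hat H$ on $W$, which is $V_{\Lambda'}$.
\end{proof}

\section{Conditions equivalent to representability}\label{conditions}

\subsection{Improving a state}
Call a target $p$ \emph{unobstructed} if it lies in $\cone(\Lambda\setminus D)$ for every admissible $D$. Since the entries of $p$ and of each root vector sum to $N$, any solution of $Y_\Gamma^Tv=p$ has entries summing to one. Taking $D$ empty, we see that an unobstructed target lies in $[0,1]^d$.

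For nonzero $\psi\in V_\Lambda$, define its \emph{distance} from $p$ to be
\[ \delta(\psi)=\min_{k\in K}\bigl\|\rho(\psi)/\|\psi\|^2-kPk^{-1}\bigr\|. \]
For a unit vector $\psi$, in the notation \eqref{notation}, let
\[ D_\psi=\{I\in\Lambda\mid Y_Ih<\beta-\kappa/2\}. \]
Call a pair $(i,j)$ \emph{free} if $i<j$, the two indices are in the same species, and $h_j-h_i>\kappa/4$. For $\xi\in V_\Lambda$ define $r(\xi)\ge0$ by
\[ r(\xi)^2=\sum_{(i,j)\text{ not free}}|\la\xi,\hat E_{ij}\psi\ra|^2. \]
The following is the main estimate of the paper.

\begin{theorem}\label{descent}
There is an absolute constant $C\ge18$ with the following property. Let $0<\eps\le1$ and $L\ge Cd/\eps^2$. Let $p$ be an unobstructed target and let $\psi\in V_\Lambda$ be a unit vector. Suppose that the diagonal of $\rho(\psi)$ is sorted, that its off-diagonal part has norm at most $L^{-43}$, and that $\|h\|\ge\eps$.
\begin{enumerate}
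\item If $\sigma>L^{-9}$, let $\psi'=g\psi$, where $g=\Id-L^{-23}H\in G$.
\item If $\sigma\le L^{-9}$, then for every $\Gamma\subset D_\psi$ with $|\Gamma|=\min(|D_\psi|,d^2)$ there is a unit vector $\xi\in V_\Gamma$ with $r(\xi)\le L^{-8}$. Let $\psi'=\psi+L^{-5}\xi$, where $\xi$ is any unit vector in $V_\Gamma$ with $r(\xi)\le2L^{-8}$.
\end{enumerate}
In both cases $\delta(\psi')\le\|h\|-\frac12L^{-42}$.
\end{theorem}

\begin{proof}
The symbol $O(x)$ stands for a number, vector or matrix whose norm is at most an absolute constant times $x$; the constant does not depend on $C$. We have $|h_i|\le1$, $\eps^2\le\kappa\le d$, and $\rho(\psi)=P+H+O(L^{-43})$.

First suppose that $\sigma>L^{-9}$. Put $s=L^{-23}$ and $\chi=\hat H\psi-\beta\psi$, so that $\chi\perp\psi$ and $\|\chi\|=\sigma\le d$. The matrix $g$ multiplies $e_I$ by
\[ \prod_{i\in I}(1-sh_i)=1-sY_Ih+O(s^2d^2). \]
Hence $\psi'/\|\psi'\|=\psi-s\chi+O(s^2d^2)$. By \eqref{bilinear},
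\[ \rho(\psi')/\|\psi'\|^2=P+H-sZ+O(L^{-43}),\qquad Z=\rho(\chi,\psi)+\rho(\psi,\chi). \]
Here $\tr(HZ)=2\operatorname{Re}\la\chi,\hat H\psi\ra=2\sigma^2$ and $\|Z\|\le2\sqrt d\,\sigma$. Therefore
\[ \|H-sZ\|^2\le\kappa-4s\sigma^2+4ds^2\sigma^2\le\kappa-2s\sigma^2, \]
and $\|H-sZ\|\le\|h\|-s\sigma^2/\|h\|\le\|h\|-L^{-42}$. So $\delta(\psi')\le\|h\|-L^{-42}+O(L^{-43})$, which gives the assertion when $C$ is large.

Now suppose that $\sigma\le L^{-9}$, and write $D=D_\psi$. We begin by finding $\xi$. If $p$ were in $\cone(\Lambda\setminus D)$, it would be a convex combination of root vectors of degree at least $\beta-\kappa/2$. But $p\cdot h=\beta-\kappa$. Since $p$ is unobstructed, $D$ is not admissible.

Let $\phi$ be the part of $\psi$ in degrees at least $\beta-\kappa/4$. Then $\phi\in V_{\Lambda\setminus D}$, and by \eqref{residual},
\begin{equation}\label{truncation}
 \|\psi-\phi\|\le4\sigma/\kappa\le L^{-8}/\sqrt d.
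\end{equation}
The rows of the matrix \eqref{tangent} that are indexed by $\Gamma$ are linearly dependent. If $\Gamma=D$, this is because $D$ is not admissible. Otherwise there are $d^2$ such rows and fewer than $d^2$ columns. So there is a unit vector $\xi\in V_\Gamma$ orthogonal to $\hat E_{ij}\phi$ for all $i>j$ in the same species.

If $i$ and $j$ are in different species, then $\hat E_{ij}\phi$ is orthogonal to $V_\Lambda$. If $h_j-h_i\le\kappa/4$, then $\hat E_{ij}\phi$ involves only degrees at least $\beta-\kappa/2$, and is orthogonal to $V_D$. Thus $\la\xi,\hat E_{ij}\phi\ra=0$ for every pair that is not free. By \eqref{bilinear} and \eqref{truncation}, $r(\xi)\le\|\rho(\xi,\psi-\phi)\|\le L^{-8}$.

Next let $\xi\in V_\Gamma$ be any unit vector with $r(\xi)\le2L^{-8}$, and put $t=L^{-5}$. Let $M$ be the Hermitian matrix with
\[ M_{ji}=\overline{M_{ij}}=\la\xi,\hat E_{ij}\psi\ra\qquad\text{for free pairs }(i,j), \]
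and with all other entries zero. Then $\|M\|\le2\sqrt d$, and $M$ differs from $\rho(\xi,\psi)+\rho(\psi,\xi)$ by a matrix of norm at most $2r(\xi)$. Since $\xi\perp\phi$, we get $\|\psi'\|^2=1+t^2+O(L^{-13})$ from \eqref{truncation}. It follows that
\begin{equation}\label{newrho}
 \rho(\psi')/\|\psi'\|^2=P+H+tM+t^2\bigl(\rho(\xi)-P-H\bigr)+O(L^{-12}).
\end{equation}

We remove the term $tM$ by rotating $P$. Because $p+h$ is sorted, every free pair satisfies
\begin{equation}\label{gap}
 p_i-p_j\ge h_j-h_i>\kappa/4.
\end{equation}
Put $X_{ij}=M_{ij}/(p_j-p_i)$ wherever $M_{ij}\ne0$, and $X_{ij}=0$ elsewhere. Then $X$ is block diagonal and skew-Hermitian, $[X,P]=M$, and $\|X\|\le8\sqrt d/\kappa\le L$. Since $\|[X,[X,M]]\|\le4L^3$, Taylor's formula gives
\begin{equation}\label{newP}
 e^{tX}Pe^{-tX}=P+tM+\tfrac12t^2[X,M]+O(L^{-12}).
\end{equation}
Subtracting \eqref{newP} from \eqref{newrho}, we obtain
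\[ \delta(\psi')\le\|H+t^2Z\|+O(L^{-12}),\qquad Z=\rho(\xi)-P-H-\tfrac12[X,M], \]
where $\|Z\|\le2\sqrt d+16d/\kappa\le L$.

By \eqref{gap}, the rotation contributes with a favorable sign:
\[ \tr(H[X,M])=\tr([H,X]M)=2\sum_{(i,j)\text{ free}}\frac{h_j-h_i}{p_i-p_j}\,|M_{ij}|^2\ge0. \]
Also $\tr(H\rho(\xi))=\la\xi,\hat H\xi\ra<\beta-\kappa/2$, because $\xi\in V_D$, while $\tr(H(P+H))=\beta$. Hence $\tr(HZ)\le-\kappa/2$, and
\[ \|H+t^2Z\|^2\le\kappa-t^2\kappa+t^4L^2\le\kappa(1-t^2/2). \]
So $\|H+t^2Z\|\le\|h\|-t^2\eps/4\le\|h\|-L^{-11}$. We conclude that $\delta(\psi')\le\|h\|-L^{-11}+O(L^{-12})$, which again gives the assertion when $C$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
\begin{proof}
If $D$ is admissible and $p\notin\cone(\Lambda\setminus D)$, there is an $h$ with $p\cdot h<0$ and $Y_Ih\ge0$ on $\Lambda\setminus D$. By Theorem \ref{necessity}, $p$ is not representable.

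Conversely, let $p$ be unobstructed. Then $\Lambda$ is nonempty. Choose a unit vector $\psi$ that minimizes $\delta$. After applying an element of $K$, the matrix $\rho(\psi)$ is diagonal and sorted, and then $\delta(\psi)=\|h\|$ by \eqref{HW}. If this number were positive, Theorem \ref{descent} with $\eps=\min(1,\|h\|)$ would contradict minimality. So $\rho(\psi)=P$.
\end{proof}

\subsection{Examples}
Rescaling by $H$ does not improve a soliton to first order. The next two examples show the two things that can happen there.

\begin{example}\label{BDagain}
For the soliton in Example \ref{BDexample} we have $\beta-\kappa/2=-\frac14$, so $D_\psi$ consists of the single configuration $124$. This set is admissible, since $\hat E_{43}e_{123}=e_{124}$. Every other configuration meets $\{1,2,4\}$ in at most two elements. We recover the Borland--Dennis inequality $p_1+p_2+p_4\le2$, which the target violates.
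\end{example}

\begin{example}
In the same system, let $p=\frac12\mathbf 1$ and $\psi=e_{123}$. This is a soliton with $\beta=\kappa=\frac32$, and $D_\psi$ consists of the other $19$ configurations. The matrix \eqref{tangent} has only $15$ columns, so $D_\psi$ is not admissible. The vector $\xi=e_{456}$ has $r(\xi)=0$, and the normalization of $\psi+t\xi$ reaches the target at $t=1$.
\end{example}

\section{The algorithm}\label{running}

We now prove Theorem \ref{algorithm}.

\begin{proof}
If $p\notin[0,1]^d$, or its entries do not sum to $N$, it is not representable. Otherwise we relabel the orbitals within each species so that $p$ is a target. It is enough to achieve the error $2\eps$. Let $L$ be the least power of two with $L\ge Cd/\eps^2$.

Start with $\psi=e_I$ for any $I\in\Lambda$, and repeat the following round. The quantities $\rho$, $h$, $\sigma$, $D_\psi$ and $r$ refer to $\psi/\|\psi\|$.
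\begin{enumerate}
\item[(a)] Replace $\psi$ by $k\psi$, where $k\in K$ reduces the norm of the off-diagonal part of $\rho$ to at most $L^{-44}$. Then apply the permutation in $K$ that sorts the diagonal.
\item[(b)] If $\|h\|\le\eps$, output $\psi$ and stop.
\item[(c)] If $\sigma>L^{-9}$, apply the element $\Id-L^{-23}H$ of $G$ to $\psi$. Otherwise list a set $\Gamma$ of $\min(|D_\psi|,d^2)$ elements of $D_\psi$. If $\Gamma$ is empty, report that $p$ is not representable and stop. If not, find a unit vector $\xi\in V_\Gamma$ that minimizes $r(\xi)^2$ to within $L^{-16}$, and add $L^{-5}\|\psi\|\xi$ to $\psi$.
\end{enumerate}
If $4L^{43}$ rounds pass without output, report that $p$ is not representable.

The entries of $k$ and of $\Id-L^{-23}H$, and the coefficients of the added vector, are rounded before they are used, so that their real and imaginary parts are multiples of $L^{-50}$. After each round $\psi$ is multiplied by a power of two to keep its norm in $[1,2)$. Each rounding changes the resulting vector by $O(d^2L^{-50})$. By \eqref{bilinear}, it changes $\rho$ and $\delta$ by $O(L^{-47})$.

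We check correctness, enlarging $C$ if necessary. After step (a) the off-diagonal part has norm at most $L^{-43}$, so any output has error at most $2\eps$. Suppose that $p$ is representable. Then it is unobstructed, and Theorem \ref{descent} applies whenever step (c) is reached. In particular, when $\sigma\le L^{-9}$, the set $\Gamma$ is nonempty and the chosen $\xi$ has $r(\xi)\le2L^{-8}$. By \eqref{HW}, after step (a) we have $\|h\|\le\delta(\psi)+L^{-43}$. So each completed round lowers $\delta$ by at least
\[ \tfrac12L^{-42}-L^{-43}-O(L^{-47})\ge\tfrac14L^{-42}. \]
Initially $\delta\le\sqrt d<L$. Hence the algorithm outputs a state within $4L^{43}$ rounds.

It remains to bound the cost of a round. We store $\psi$ as a list of Slater determinants, each given by a $d\times N$ matrix. An element of $G$ multiplies these matrices and leaves their number unchanged, while step (c) appends at most $d^2$ new ones. All entries are dyadic, and their bit length grows by $O(\log L)$ in each round. So the list has polynomial size throughout.

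The inner product of the Slater determinants with matrices $A$ and $B$ is $\det(A^*B)$, and an operator $\hat X$ maps a Slater determinant to a sum of $N$ of them. Therefore $\|\psi\|^2$, $\rho$, $h$, $\beta$, $\sigma^2$ and the matrix of the Hermitian form $r^2$ on $V_\Gamma$ can be computed exactly in polynomial time. The set $\Gamma$ is found by Lemma \ref{listing}. Finally, $k$ and $\xi$ are found by diagonalizing Hermitian matrices of size at most $d^2$ with inverse polynomial error. This takes polynomial time, for instance by Jacobi's method \cite{GV}.
\end{proof}

\section{Adding states}\label{adding}

For a system $\Lambda$, let $\mathcal C(\Lambda)$ be the set of sorted vectors $a$ with $\diag(a)\in\rho(V_\Lambda)$. By Theorem \ref{criterion} and scaling,
\begin{equation}\label{thecone}
 \mathcal C(\Lambda)=\{a\mid a\text{ is sorted}\}\cap\bigcap_{D\text{ admissible}}\cone(\Lambda\setminus D).
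\end{equation}
Thus $\mathcal C(\Lambda)$ is a convex cone. Among sorted vectors it is defined by finitely many inequalities $a\cdot h\ge0$, where each $h$ is an integer vector with $|h_i|\le d!$ that satisfies the hypothesis of Theorem \ref{necessity}. We call these the \emph{defining vectors} of $\Lambda$.

\begin{lemma}\label{centroid}
Let $\Sigma$ be a large sector of $\Lambda$. If $A\in\rho(V_\Lambda)$ and $t\ge0$, then $A+t\diag(\omega_\Sigma)\in\rho(V_\Lambda)$.
\end{lemma}

\begin{proof}
We first show that $\omega=\omega_\Sigma$ is representable for the simple system $\Sigma$. If not, there is an admissible $D\subset\Sigma$ with $\omega\notin\cone(\Sigma\setminus D)$. By Carath\'eodory's theorem, $\omega\in\cone(\Gamma)$ for some $\Gamma\subset\Sigma$ with $|\Gamma|\le d$. Every permutation $\pi$ that preserves each species fixes $\omega$, so $\pi\Gamma$ must meet $D$. If $\pi$ is chosen uniformly at random, then $\pi I$ is uniformly distributed in $\Sigma$ for each $I\in\Gamma$. Hence $1\le d\,|D|/|\Sigma|<d^3/|\Sigma|$, a contradiction.

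So $\omega\in\mathcal C(\Lambda)$. The matrix $\diag(\omega)$ commutes with $K$, and we may therefore assume that $A=\diag(a)$ with $a\in\mathcal C(\Lambda)$. By convexity, $a+t\omega\in\mathcal C(\Lambda)$.
\end{proof}

We can now prove Theorem \ref{structure}.

\begin{proof}
Given data of the stated kind, we have $\rho(V_{\Lambda_{j+1}})\subset\rho(V_{\Lambda_j})$ for each $j$. Applying Lemma \ref{centroid} to $\Lambda_{m-1},\dots,\Lambda_0$ in turn shows that the right side of \eqref{decomposition} lies in $\rho(V_{\Lambda_0})$. If it equals $\diag(p)$, it is the density matrix of a unit vector, since its trace is $N$.

For the converse we prove the following by induction on $\rank Y_\Lambda$: for every system $\Lambda=\Lambda_0$, each $A\in\rho(V_\Lambda)$ is conjugate under $K$ to a diagonal matrix that has the form of the right side of \eqref{decomposition}, with $m\le\rank Y_\Lambda$. We may assume that $A=\diag(a)$ with $a\in\mathcal C(\Lambda)$.

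Suppose that $\Lambda$ has no large sector; this includes the case in which $\Lambda$ is empty. By Theorem \ref{formula}, $A=\sum_\Sigma\rho(\psi_\Sigma)$ with $\psi_\Sigma\in V_\Sigma$. The Hermitian matrices form a real vector space of dimension $d^2$, so $A=\sum v_\Sigma\rho(\psi_\Sigma)$ for some $v\ge0$ with at most $d^2$ nonzero entries. By Theorem \ref{formula} again, $A$ is the density matrix of $\sum\sqrt{v_\Sigma}\,\psi_\Sigma$. This vector has at most $d^5$ nonzero coefficients, and we take $m=0$.

Suppose instead that $\Lambda$ has a large sector $\Sigma_0$, with centroid $\omega$. The vector $a-t\omega$ is sorted for every $t$, and it is not in $\mathcal C(\Lambda)$ when $t$ is large. Let $t_0\ge0$ be the largest value for which it is in $\mathcal C(\Lambda)$. Then some defining vector $h$ satisfies
\[ (a-t_0\omega)\cdot h=0,\qquad \omega\cdot h>0. \]
Let $\Lambda_1$ be the system cut by $h$. We have $Y_{\Lambda_1}h=0$ and $Y_\Lambda h\ne0$, so $\rank Y_{\Lambda_1}<\rank Y_\Lambda$. By Theorem \ref{necessity}, $\diag(a-t_0\omega)$ is conjugate under $K$ to a matrix in $\rho(V_{\Lambda_1})$, to which we apply the induction hypothesis. The unitary group of $\Lambda_1$ is contained in $K$, and $K$ commutes with $\diag(\omega)$. Adding $t_0\diag(\omega)$ therefore completes the induction.

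Finally, two diagonal matrices that are conjugate under $K$ differ by a permutation within the species. Applying this permutation to all the data gives \eqref{decomposition}.
\end{proof}

\section{Certificates}\label{certificates}

It remains to prove Theorem \ref{exact}. As in \cite{BCMW}, a negative answer is certified by a rank condition and a positive answer by an approximate solution. The point here is that both certificates have size polynomial in $d$ and the bit length of $p$.

\begin{proof}
We may assume that $p$ is a target. Suppose first that it is not representable. By Theorem \ref{criterion}, there are an admissible set $D$ and an integer vector $h$ with $|h_i|\le d!$ such that $p\cdot h<0$ and $Y_Ih\ge0$ on $\Lambda\setminus D$. The matrix \eqref{tangent} has fewer than $d^4$ entries, each of which is zero or, up to sign, a coefficient of $\phi$. Some minor of order $|D|$ is a nonzero polynomial of degree less than $d^2$ in these coefficients. So the rank $|D|$ is attained by a $\phi$ with fewer than $d^4$ nonzero coefficients, all in $\{1,\dots,d^2\}$.

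The certificate is $(D,h,\phi)$. The verifier checks that $D\subset\Lambda$, that $\phi\in V_{\Lambda\setminus D}$, that the matrix \eqref{tangent} has rank $|D|$, and that $p\cdot h<0$. It then uses Lemma \ref{listing} to list up to $d^2$ configurations with $Y_Ih<0$, and checks that they all lie in $D$. Since $|D|<d^2$, success means that the list is complete. By Theorem \ref{necessity}, no representable target passes these checks. Hence the problem is in $\mathrm{coNP}$.

Now suppose that $p$ is representable. Let $b$ be a common denominator of its entries and put $\eta=1/(2bd\cdot d!)$. Take the data of Theorem \ref{structure}, naming each sector $\Sigma_j$ by one of its configurations. Taking traces shows that $t_j\le1$ and $\|\psi\|\le1$. Round the numbers $t_j$ and the nonzero coefficients of $\psi$ to rationals of polynomial bit length, keeping $t_j\ge0$, so that the right side $A$ of \eqref{decomposition} satisfies $\|A-\diag(p)\|\le\eta$. The rounded data form the certificate.

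The verifier checks this inequality, and checks that the data are of the kind stated in Theorem \ref{structure}. This takes polynomial time. Indeed, membership of a configuration in $\Lambda_j$ is tested with the cutting vectors, the size of a sector is a product of binomial coefficients, and the centroid of the sector containing $I$ has the value $|I\cap B|/|B|$ on the species $B$.

If the checks succeed for a target $p$, then $A\in\rho(V_\Lambda)$, by the first paragraph of the proof of Theorem \ref{structure}. The sorted eigenvalue vector $a$ of $A$ thus lies in $\mathcal C(\Lambda)$, and $\|a-p\|\le\eta$ by \eqref{HW}. For each defining vector $h$,
\[ p\cdot h\ge a\cdot h-\eta\|h\|\ge-\frac1{2b}. \]
Since $p\cdot h$ is an integer multiple of $1/b$, it is nonnegative. So $p\in\mathcal C(\Lambda)$, and $p$ is representable. Hence the problem is in $\mathrm{NP}$.
\end{proof}

\end{document}
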